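\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Relative expander entropy for Ricci flow]{Relative expander entropy for Ricci flow and self-similarity after conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a relative expander entropy for Ricci flows coming out of a cone and prove that it is monotone. It is a renormalized volume whose weight is built from a solution of the forward heat equation. We deduce that a Ricci flow which resolves an isolated conical singularity is modeled on gradient expanding solitons, and so is, at large times, an immortal flow on an asymptotically conical manifold. These results hold in all dimensions. They assume a logarithmic rate of approach to the cone and, in the first case, a volume bound, but no sign condition and no scale-invariant bound on the curvature. We also show that asymptotically conical expanding breathers are gradient solitons.
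\end{abstract}

\maketitle

\section{Introduction}\label{IntroSec}
A Riemannian manifold $(M,g)$ of dimension $n\geq 3$ is a \emph{gradient expanding soliton}, or \emph{expander}, if for some function $f$
$$
\nabla^2 f=\Ric+\frac g2 .
$$
A complete expander generates a self-similar solution of the Ricci flow equation $\partial_tg=-2\Ric$ for $t>0$, and this solution carries a function $F$ with
\begin{equation}\label{ExpanderEqn}
\nabla^2F=t\Ric+\frac g2 .
\end{equation}
We also use the word expander for any solution, complete or not, on which \eqref{ExpanderEqn} can be solved. Fix a closed $(n-1)$-manifold $(N,\gamma)$, possibly disconnected, and let $\cC$ be the cone $(0,\infty)\times N$ with metric $g_\cC=dr^2+r^2\gamma$. The flow of an expander asymptotic to $\cC$ has $\cC$ as its initial condition. Since the examples of Feldman--Ilmanen--Knopf \cite{FIK}, the expected picture of a conical singularity has been a shrinking soliton before the singular time, a cone at that time, and an expander afterwards. Perelman's monotonicity formula \cite{Perelman} explains the shrinker. To explain the expander one needs a quantity that is monotone \emph{after} the singularity.

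For mean curvature flow, Ilmanen proposed to renormalize the divergent integral $\int_\Sigma e^{|\mathbf x|^2/4}$. This was carried out by Deruelle--Schulze \cite{DS1} for pairs of self-expanders and by Bernstein--Wang \cite{BW} for hypersurfaces trapped between two self-expanders. The latter authors obtained a forward monotonicity formula and concluded that trapped flows out of a cone are initially self-similar. In Ricci flow there is no position vector from which to make the weight. The expander entropy of Feldman--Ilmanen--Ni \cite{FIN} uses instead a solution of the conjugate heat equation of finite mass, whereas the natural density on an asymptotically conical expander grows like $e^{r^2/4t}$. Deruelle--Schulze \cite{DS2} defined a relative entropy for two metrics that are both expanders already. Self-similarity of flows out of cones has been proved under positivity or pinching of the curvature \cite{SS,DSS}, for certain K\"ahler flows \cite{LChen}, and at the level of formal expansions \cite{LW}. It also holds for the flows obtained by gluing in \cite{GS}. As far as we know, the general case was open, even under the bound $|\Rm|\leq C/t$.

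In this paper we obtain the forward monotonicity formula for Ricci flow. Given a solution of
\begin{equation}\label{HeatEqn}
(\partial_t-\Delta)F=-\frac n2
\end{equation}
along the flow, and writing $R$ for the scalar curvature, set
\begin{equation}\label{DefEqn}
\begin{gathered}
S=\nabla^2F-t\Ric-\frac g2,\qquad Q=|\nabla F|^2+2t\Delta F-t^2R-nt,\\
P=Q-F,\qquad d\mu_t=t^{-n/2}e^{Q/t}\,dv_{g(t)} .
\end{gathered}
\end{equation}
On $\Real^n$, with $F=|\mathbf x|^2/4$, the density of $\mu_1$ is Ilmanen's weight. Our starting point is that on a closed manifold
\begin{equation}\label{ClosedEqn}
\frac{d}{dt}\mu_t(M)=-\int_M\left(\frac{2|S|^2}{t}+\frac{|\nabla P|^2}{t^2}\right)d\mu_t .
\end{equation}
We show that this formula can be renormalized on a cone and localized at a conical point.

Unless we say otherwise, a \emph{Ricci flow} is a smooth solution on $M\times(0,T)$, with $M$ connected, whose slices are complete and whose curvature is bounded on each compact time interval. It \emph{emerges from a conical singularity} modeled on $\cC$ if there are a connected open set $U\subseteq M$, a proper continuous function $r\colon U\to[0,r_0)$, and a diffeomorphism $\set{r>0}\cong(0,r_0)\times N$ with first component $r$, so that the following holds. As $t\to0$, $g(t)$ converges in $C^\infty_{loc}(\set{r>0})$ to a metric $g_0$, and
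\begin{equation}\label{ConeEqn}
r^k|\nabla_\cC^k(g_0-g_\cC)|\to0\quad\mbox{for every }k\geq0
\end{equation}
as $r\to0$. Nothing is assumed about the compact set $\set{r=0}$, and we put $r=r_0$ outside $U$. If $U=M$, $r_0=\infty$ and $g_0=g_\cC$, then the flow \emph{comes out of $\cC$}. Fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{thm}\label{EntropyThm}
A Ricci flow coming out of $\cC$ carries a unique solution of \eqref{HeatEqn} with $|F-r^2/4|\leq Ct$. Let $g(t)$ and $\bar g(t)$ be two such flows, possibly on different manifolds, and fix a time $\bar t$ of the second. Then
$$
E_{rel}(t)=\lim_{\rho\to\infty}\left(\int\chi\big(r/\sqrt t-\rho\big)\,d\mu_t-\int\chi\big(r/\sqrt{\bar t}-\rho\big)\,d\bar\mu_{\bar t}+\Lambda_\rho\right)
$$
exists, is finite, and is bounded below independently of $t$. For $0<t_0<t_1<T$,
$$
E_{rel}(t_0)-E_{rel}(t_1)=\int_{t_0}^{t_1}\int_M\left(\frac{2|S|^2}{t}+\frac{|\nabla P|^2}{t^2}\right)d\mu_t\,dt .
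$$
\end{thm}

Here $\Lambda_\rho$ is an explicit boundary term that is linear in the difference of the two rescaled slices; see \eqref{LambdaEqn} and Theorem \ref{RelThm}.

At a singularity the metric is only approximately a cone. Let $\omega(a)$ be the supremum over $\set{0<r\leq a}$ of
\begin{equation}\label{DefectEqn}
\sum_{k=0}^2r^k\left(|\nabla_\cC^k(\Lie_{r\partial_r}g_0-2g_0)|+|\nabla_\cC^k(\nabla^{g_0}r-\partial_r)|\right).
\end{equation}
We say that the \emph{Dini condition} holds if $\omega(a)^\theta\,da/a$ is integrable near $a=0$ for some $\theta\in(0,1)$. Given times $t_i$, let $g_i(t)=t_i^{-1}g(t_it)$. By a \emph{limit} of the $g_i$ we mean a solution of the Ricci flow equation, or more generally a Ricci flow spacetime, to which open pieces of the $g_i$ converge smoothly in the Cheeger--Gromov sense, and on whose compact subsets the functions $t_i^{-1/2}r$ stay bounded. A limit need not be complete. The following is our main result.

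\begin{thm}\label{BlowupThm}
Let $g(t)$ be a Ricci flow that emerges from a conical singularity and satisfies
\begin{enumerate}
\item the Dini condition;
\item $\liminf_{t\to0}t^{-n/2}\vol_{g(t)}(\{r\leq\sqrt t\})<\infty$.
\end{enumerate}
Then, for any sequence $t_i\to0$, every limit of the $g_i$ is an expander. Moreover, for suitable base points, a subsequence of the $g_i|_{(0,1]}$ $\mathbb F$-converges in the sense of Bamler to a metric flow whose singular set has codimension at least four and whose regular part is such a limit.
\end{thm}

\begin{rem}
We comment on the two hypotheses.
\begin{enumerate}
\item By \eqref{ConeEqn} and interpolation, the Dini condition holds when $|g_0-g_\cC|=O(|\log r|^{-1-\alpha})$ for some $\alpha>0$. It also holds when $g_0=dr^2+r^2\gamma_r$ and $|r\partial_r\gamma_r|=O(|\log r|^{-1-\alpha})$, which allows convergence as slow as $|\log r|^{-\alpha}$.
\item Hypothesis (2) holds if $R\geq-C$ and the volume measures of $g(t)$ on $U$ converge to that of $g_0$, for then $\vol_{g(t)}(\{r\leq\sqrt t\})\leq e^{Ct}\vol_{g_0}(\{0<r\leq\sqrt t\})$. Thus it holds for any continuation through a singularity that keeps the lower bound on scalar curvature and creates no volume at the vertex.
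\end{enumerate}
\end{rem}

The same argument works at large times. A complete metric $g_0$ is \emph{asymptotically conical} if the complement of a compact domain is identified with $(r_0,\infty)\times N$ so that \eqref{ConeEqn} holds as $r\to\infty$. We then extend $r$ to a smooth positive function on $M$, take the supremum defining $\omega(a)$ over $\set{r\geq a}$, and understand the Dini condition near $a=\infty$.

\begin{thm}\label{BlowdownThm}
Let $g(t)$, $t\in[0,\infty)$, be a Ricci flow whose initial metric is asymptotically conical and satisfies the Dini condition. Then the conclusions of Theorem \ref{BlowupThm} hold for any sequence $t_i\to\infty$.
\end{thm}

A curvature bound gives smooth models with the topology of the original flow.

\begin{cor}\label{SmoothCor}
In Theorem \ref{BlowupThm} assume also that $|\Rm|\leq C/t$ and $R\geq-C$ on $U$, or in Theorem \ref{BlowdownThm} that $|\Rm|\leq C/t$ and $R\geq0$. Then a subsequence of the $g_i$ converges smoothly to a complete expander with $R\geq0$ that is asymptotic to $\cC$ and diffeomorphic to $U$, respectively $M$. In particular, $N$ is connected.
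\end{cor}

Hence, in this class, the existence problem for expanders studied in \cite{Deruelle,BC} must be solved by any flow that resolves the singularity. The last assertion is in contrast with mean curvature flow, which can join the two halves of a double cone \cite{AIC}.

Another application concerns \emph{expanding breathers}, that is, Ricci flows on $[t_0,t_1]$ with $g(t_1)=\lambda\phi^*g(t_0)$ for a diffeomorphism $\phi$ and some $\lambda>1$. On noncompact manifolds these need not be solitons \cite{Topping}. The next result requires no rate of convergence to the cone.

\begin{cor}\label{BreatherCor}
An expanding breather with $g(t_0)$ asymptotically conical is, after a translation in time, an expander. In particular, an asymptotically conical expanding Ricci soliton with complete vector field admits a gradient soliton structure.
\end{cor}

The scheme of renormalizing against a reference end, and of showing that the flux through the cutoff is quadratically small, is modeled on \cite{DS1,BW,DS2}. The use of the heat equation to produce an approximate soliton potential, and of the evolution equations for its defects, is due to Deruelle--Schulze--Simon \cite{DSS}. Our variation formula is a local form of Perelman's \cite{Perelman}, and we compare flows by Kotschwar's energy method \cite{Kotschwar}. What appears to be new is the measure $\mu_t$ with the identity \eqref{ClosedEqn}, and its renormalization and localization along a flow.

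Finally, we do not prove that the limit is independent of the subsequence, and we treat only cones with smooth link. Without the Dini condition we control only the average of the defect over scales; see Theorem \ref{MonotoneThm}.

\section{Notation and preliminaries}\label{PrelimSec}
This section collects the pointwise identities and the estimates that hold away from the vertex.

\subsection{Basic notions}
A \emph{pair} $G=(g,f)$ consists of a metric and a function. Its quantities $S,Q,P$ and its measure $\mu_G$ are given by \eqref{DefEqn} with $t=1$ and $F=f$. Along a flow, the pair $(g(t)/t,F(t)/t)$ has measure $\mu_t$. For a variation $H=(h,\varphi)$ of $G$, define the vector field
$$
Z_G[H]=\nabla(2\varphi+\tr h)-\Div h-h(\nabla f).
$$
The next two lemmas are proved in Appendix \ref{ComputeApp}. We write $\Delta_L$ for the Lichnerowicz Laplacian.

\begin{lem}\label{IdentityLem}
If $F$ solves \eqref{HeatEqn} along a solution of the Ricci flow equation, then
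\begin{gather}
(\partial_t-\Delta_L)S=0,\qquad(\partial_t-\Delta)Q=-2|S|^2-\frac n2,\label{EvolEqn}\\
\nabla P=2t\Div S+2S(\nabla F),\qquad\partial_t(\nabla F)=2\Div S-\nabla\tr S,\label{BianchiEqn}
\end{gather}
where $\nabla F$ is regarded as a vector field. The first identity in \eqref{BianchiEqn} holds for every pair. Moreover, $w=t^{-n/2}e^{Q/t}$ satisfies
\begin{equation}\label{PointwiseEqn}
t(\partial_t-R)w+\Div\big(w\nabla(F-P)\big)=-\left(2|S|^2+\frac{|\nabla P|^2}{t}\right)w .
\end{equation}
\end{lem}

\begin{lem}\label{VariationLem}
Let $G=(g,f)$ be a pair.
\begin{enumerate}
\item The variation of $d\mu_G$ in the direction $H=(h,\varphi)$ is
$$
\Div\big(e^QZ_G[H]\big)\,dv-\big(\langle S,h\rangle+dP(Z_G[H])\big)\,d\mu_G .
$$
\item Let $Y$ be a vector field, $\Omega_{ij}=\nabla_iY_j-\nabla_jY_i$, and $H=(2S+\Lie_Yg,\,P-\tr S+Yf)$. Then
$$
Z_G[H]=\nabla P+Y+2S(Y)+\Omega(\nabla P,\cdot)-e^{-Q}\Div(e^Q\Omega).
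$$
\end{enumerate}
\end{lem}

\subsection{Conventions}\label{Conventions}
From now on we are in one of three cases:
\begin{enumerate}
\item[(A)] the flow emerges from a conical singularity, and $t$ is small;
\item[(B)] the flow is defined on $[0,\infty)$ and $g_0=g(0)$ is asymptotically conical;
\item[(C)] the flow comes out of $\cC$.
\end{enumerate}
The Dini condition is not assumed until Section \ref{LimitSec}. In all cases $R\geq-n/(2t)$ by the maximum principle. For a tensor $T$ on a subset of the cone, $|T|_k=\sum_{l\leq k}|\nabla^l_\cC T|$ denotes the pointwise norm.

We use Perelman's pseudolocality theorem in the form of \cite{Lu}. It says that if a complete flow of bounded curvature initially has $|\Rm|\leq a^{-2}$ on $B(x,a)$ and $\vol B(x,a)\geq va^n$, then $|\Rm|(x,t)\leq(ca)^{-2}$ for $t\leq(ca)^2$, where $c=c(n,v)>0$. Apply it with $a$ a small multiple of $r(x)$, starting in cases (A) and (C) from times that tend to $0$. Together with Shi's local estimates for initial data with derivative bounds \cite[Theorem 3.29]{MT}, it gives a constant $K_0\geq1$ so that
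\begin{equation}\label{ExteriorEqn}
|\nabla^k\Rm|\leq C_kr^{-2-k},\qquad|\nabla_\cC^k(g(t)-g_0)|\leq C_kt\,r^{-2-k}
\end{equation}
on the \emph{exterior region} $\{r\geq K_0\sqrt t\}$. This region is further restricted to $r\leq r_1$ in case (A) and to $r\geq r_1$ in case (B), for a fixed $r_1$. In case (A) we always assume $4K_0\sqrt t<r_1$.

Fix a smooth nondecreasing function $\beta$ on $\Real$ with $\beta(x)=3/2$ for $x\leq1$ and $\beta(x)=x$ for $x\geq2$, and let
$$
b=K_0^2t\,\beta\big(r/(K_0\sqrt t)\big)^2 .
$$
This function is constant in space where $r\leq K_0\sqrt t$. Hence \eqref{ExteriorEqn} gives
\begin{equation}\label{BarrierEqn}
|b-r^2|\leq Ct,\qquad|\nabla\sqrt b|+|(\partial_t-\Delta)b|\leq C
\end{equation}
on $\set{r\leq r_1}$ in case (A) and on $M$ otherwise. In case (B) we also use here that the flow is smooth on the compact set where $r\leq r_1$ and $K_0\sqrt t\leq r_1$.

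\subsection{The potential}

\begin{lem}\label{PotentialLem}
There is a solution $F$ of \eqref{HeatEqn}, on $\set{r\leq r_1/2}$ in case \textup{(A)} and on $M$ otherwise, with the following properties:
\begin{enumerate}
\item $|F-r^2/4|\leq Ct$;
\item $|\nabla^k_\cC F|\leq C_kr^{2-k}$ where $r\geq2K_0\sqrt t$ and, in case \textup{(B)}, $r\geq2r_1$;
\item in case \textup{(A)}, $Q\leq C(r^2+t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tau_i\to0$. Let $a_i=r_1$ in case (A) and $a_i\to\infty$ otherwise. Solve \eqref{HeatEqn} on the compact domain $\set{r\leq a_i}$ for $t\geq\tau_i$, with $F_i=b/4$ on the parabolic boundary. By \eqref{BarrierEqn} and the maximum principle, $|F_i-b/4|\leq Ct$. By \eqref{ExteriorEqn}, the Schauder estimates at scale $r$, interior in space and up to the initial time, give (2) for $F_i$. A subsequence converges locally smoothly to a solution satisfying (1) and (2).

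For (3), let $Q_i$ be the quantity formed from $F_i$. At time $\tau_i$ the function $F_i$ is constant on $\{r\leq K_0\sqrt{\tau_i}\}$, so there $Q_i=-\tau_i^2R-n\tau_i\leq0$. On the rest of the parabolic boundary of $\set{r\leq r_1/2,\ t\geq\tau_i}$ one has $Q_i\leq Cb$, by \eqref{ExteriorEqn}, the choice of initial data and (2). By \eqref{EvolEqn}, $Q_i$ is a subsolution of the heat equation, while $b+C't$ is a supersolution for large $C'$. Hence $Q_i\leq C(b+C't)$, and (3) follows.
\end{proof}

By (1), (2) and the equation, $F$ extends smoothly to $t=0$ on the conical region, with value $r^2/4$.

\subsection{Decay estimates}\label{DecaySec}
Let $V=\frac12r\partial_r$ and let $\Phi_s(r,x)=(e^{s/2}r,x)$ be its flow. For $s=\log t$ and $\tau\in[0,1]$ set
$$
g^s(\tau)=e^{-s}\Phi_s^*g(e^s\tau),\qquad F^s(\tau)=e^{-s}\Phi_s^*F(e^s\tau),
$$
and let
$$
G(s)=(g^s(1),F^s(1)),\qquad Y=V-\nabla F^s(1).
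$$
Differentiating and using \eqref{HeatEqn} gives, for $G(s)=(g,f)$,
\begin{equation}\label{RescaledEqn}
\begin{split}
\partial_sG&=\left(\Lie_Vg-2\Ric-g,\ \Delta f+Vf-f-\tfrac n2\right)\\
&=(2S+\Lie_Yg,\ P-\tr S+Yf).
\end{split}
\end{equation}

Fix $\theta\in(0,1)$ and $\kappa$ with $\theta<2\kappa-1<1$, and put $\eta=e^{-\kappa r^2/4}$. On subsets of $\set{r\geq1}$ we write $u\lesssim v$ if $u\leq Cr^Cv$. Constants never depend on $s$, or on the radius $\rho$ and index $j$ introduced below. A pair is \emph{tame} on such a subset if
$$
\tfrac12g_\cC\leq g\leq2g_\cC,\qquad|G|_3\lesssim1,\qquad|S|_1\lesssim\eta,\qquad Q\leq\frac{r^2}4+C .
$$
By \eqref{BianchiEqn} a tame pair also has $|\nabla P|\lesssim\eta$. Two pairs are \emph{close} if $|G_1-G_0|_3\lesssim\eta$. A pair that is close to a tame pair and satisfies the first of the four inequalities is tame. In particular, this applies to convex combinations of two close tame pairs.

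In case (A) let $\omega_i=\omega(e^{-i/4})$, and in case (B) let $\omega_i=\omega(e^{i/4})$. By \eqref{ConeEqn}, $\omega_i$ decreases to $0$. Starting from $\epsilon_{i_0}=1\geq\omega_{i_0}$, define $\epsilon_{i+1}=\max\set{\epsilon_i/2,\omega_{i+1}}$. Then $\epsilon_i\to0$ and $\epsilon_i/2\leq\epsilon_{i+1}\leq\epsilon_i$. If the Dini condition holds with exponent $\theta$, then $\sum\epsilon_i^\theta<\infty$. Below, $j$ is an integer of large absolute value, negative in case (A) and positive in case (B). Put $\epsilon_j=\epsilon_{|j|}$ and define $\rho_j>0$ by
$$
e^{-\rho_j^2/4}=\epsilon_j .
$$
Thus $\rho_j\to\infty$, $\rho_j\leq2|j|^{1/2}$ and $|\rho_{j+1}-\rho_j|\leq1$.

The next proposition provides reference pairs that are close to the flow but vary only as fast as the initial cone does.

\begin{prop}\label{DecayProp}
If $K$ is sufficiently large, then the following is true:
\begin{enumerate}
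\item In cases \textup{(A)} and \textup{(B)} there are tame pairs $\bar G_j$ on $\set{4K\leq r\leq\rho_j+2}$ so that, for $s\in[j,j+1]$, on this set $G(s)$ is tame, is close to $\bar G_j$, and satisfies
\begin{equation}\label{SYEqn}
|S|_3+|Y|_2\lesssim\eta .
\end{equation}
Moreover, $|\bar G_{j+1}-\bar G_j|_3\leq C\epsilon_j^\kappa$ where both are defined.
\item In case \textup{(C)}, on $\set{r\geq4K}$ every $G(s)$ is tame and satisfies \eqref{SYEqn}. Any two such pairs, from the same or different flows out of $\cC$, are close.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\delta\in(0,1)$ with $\kappa'=(1+\delta)^{-4}>\kappa$. We first prove (1). For $s\in[j,j+1]$, the map $\Phi_s$ takes $\set{K\leq r\leq4\rho_j}$ into the set where \eqref{DefectEqn} is at most $\epsilon_j$. Let $Y(\tau)=V-\nabla F^s(\tau)$. At $\tau=0$ one has $Y=\frac r2(\partial_r-\nabla r)$ and $2S=\Lie_Vg-g-\Lie_Yg$, and $\partial_sg^s(0)=\Lie_Vg^s(0)-g^s(0)$. Hence, on this annulus,
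\begin{equation}\label{InitialEqn}
|g^s(0)-g^j(0)|_2+r^{-1}|Y(0)|_2+|S(0)|\leq C\epsilon_j .
\end{equation}

To construct $\bar G_j$, let $m(r)=K\beta(r/K)$ and $g_*=dr^2+m^2\gamma$. This is a complete metric of bounded geometry on $\Real\times N$. Its curvature is $O(K^{-2})$ and it equals $g_\cC$ for $r\geq2K$. Let
$$
\bar g_j(0)=g_*+\big(1-\chi(r/K-2)\big)\,\chi(r/\rho_j-3)\,\big(g^j(0)-g_\cC\big).
$$
By \eqref{ConeEqn}, $\bar g_j(0)-g_*$ tends to $0$ uniformly with all derivatives as $|j|\to\infty$. For large $K$, Shi's theorem \cite{Shi} gives Ricci flows $\bar g_j(\tau)$, $\tau\in[0,1]$, with uniform bounds on all derivatives with respect to $g_*$. Taking $K$ and then $|j|$ large, we may assume that these flows, and the flows $g^s$ on the annulus above, lie between $(1+\delta)^{-1}g_*$ and $(1+\delta)g_*$ wherever they are used below. Since $|\Delta m^2|\leq Cm^2$, exhaustion and interior estimates give a solution $\bar F_j$ of \eqref{HeatEqn} along $\bar g_j$ with $\bar F_j(0)=m^2/4$ and $|\nabla^k\bar F_j|\leq C_km^2$. Set $\bar G_j=(\bar g_j(1),\bar F_j(1))$.

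Fix $r_*\in[4K,\rho_j+2]$ and let $d=r_*-3K-1$. Then $\epsilon_j\leq e^{-d^2/4}$, and $\bar g_j(0)=g^j(0)$ on $\set{|r-r_*|<d+1}$. By \eqref{EvolEqn} and \eqref{InitialEqn}, Lemma \ref{LocalityLem} applies on this set to $X=S$, and Lemma \ref{CompareLem} applies to $(g^s,F^s)$ and $(\bar g_j,\bar F_j)$ with $L=r_*^2$. Thus at $r=r_*$, for all $\tau\in[0,1]$,
$$
|S(\tau)|_3+|G(s)-\bar G_j|_3\lesssim e^{-\kappa'(r-3K-1)^2/4}\lesssim\eta .
$$
Integrating the second identity of \eqref{BianchiEqn} in $\tau$ and using \eqref{InitialEqn} gives $|Y|_2\lesssim\eta$.

It remains to bound $Q$ in order to see that $G(s)=(g,f)$ is tame. By Lemma \ref{PotentialLem}, the function $f-r^2/4=\int_0^1(\Delta F^s-\frac n2)\,d\tau$ has gradient $O(r^{-1})$. Therefore
$$
|\nabla f|^2=Vf-Yf=\frac{r^2}4+O(1).
$$
As $\Delta f$ and $R$ are bounded, $Q\leq r^2/4+C$. So $G(s)$ is tame, and then so is $\bar G_j$.

Next compare two consecutive reference flows on $\set{|r-r_*|<\rho_j+1}\subset\Real\times N$. Their initial potentials agree. Their initial metrics agree for $r\leq2K$, and by \eqref{InitialEqn} they differ by at most $C\epsilon_j$ in $C^2$ on the rest of this set. Lemma \ref{CompareLem}, with $d=\rho_j$ and $L=\rho_j^2$, gives
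$$
|\bar G_{j+1}-\bar G_j|_3\leq C\rho_j^C\epsilon_j^{\kappa'}\leq C\epsilon_j^\kappa .
$$

In case (C) the left side of \eqref{InitialEqn} vanishes. The same argument, with $\epsilon=0$ and any $r_*\geq4K$, and with the two given flows compared directly, proves (2).
\end{proof}

\section{Relative expander entropy}\label{EntropySec}
In this section we renormalize the mass of $\mu_G$. Keep $\theta,\kappa,K$ as in Section \ref{DecaySec}. For $\rho\geq4K+1$ let $\chi_\rho=\chi(r-\rho)$, and let $\zeta=1-\chi(r-4K)$. Define
\begin{equation}\label{LambdaEqn}
\Lambda_\rho(G)[H]=\int d\chi_\rho\big(Z_G[H]\big)\,d\mu_G .
\end{equation}
When the end is filled in by a compact manifold, the cutoffs are extended by constants and we set $I[G]=\int(1-\zeta)\,d\mu_G\geq0$.

\begin{thm}\label{RelThm}
For $i=0,1$, let $G_i$ be a pair on a manifold obtained by attaching a compact manifold to $\set{r\geq4K}$. If $G_0$ and $G_1$ are tame and close on $\set{r\geq4K}$, then
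$$
E_{rel}[G_1,G_0]=\lim_{\rho\to\infty}\left(\int\chi_\rho\,d\mu_{G_1}-\int\chi_\rho\,d\mu_{G_0}+\Lambda_\rho(G_0)[G_1-G_0]\right)
$$
exists and $\big|E_{rel}[G_1,G_0]-I[G_1]+I[G_0]\big|\leq C$. The constant does not depend on the compact parts.
\end{thm}

The product of two factors of size $\eta$ is integrable against the weight, whereas a single factor need not be. So the point is to express everything by quadratic terms. If $G$ and $G'$ are tame and close, then their quantities $Q$ differ by $\lesssim\eta$, and so the densities of their measures differ by $\lesssim\eta e^{r^2/4}$. As $\theta<2\kappa-1$, it follows that
\begin{equation}\label{BaseEqn}
\big|\Lambda_\rho(G)[H]-\Lambda_\rho(G')[H]\big|\leq Ce^{-\theta\rho^2/4}\quad\mbox{if }|h|_1+|d\varphi|\lesssim\eta .
\end{equation}
Now let $G_0,G_1$ be tame and close on $\set{4K\leq r\leq\rho+1}$. Write $H=(h,\varphi)=G_1-G_0$ and $G_\sigma=G_0+\sigma H$, and define
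\begin{equation}\label{BulkEqn}
\cB_\rho[G_1,G_0]=-\int_0^1\!\!\int\Big(\zeta\chi_\rho\big(\langle S,h\rangle+dP(Z[H])\big)+d\zeta(Z[H])\Big)\,d\mu\,d\sigma ,
\end{equation}
where all quantities in the inner integral are those of $G_\sigma$.

\begin{lem}\label{BulkLem}
The following is true:
\begin{enumerate}
\item $|\cB_\rho[G_1,G_0]|\leq C$.
\item One has
$$
\left|\int\zeta\chi_\rho\,(d\mu_{G_1}-d\mu_{G_0})+\Lambda_\rho(G_0)[H]-\cB_\rho[G_1,G_0]\right|\leq Ce^{-\theta\rho^2/4}.
$$
\item Suppose $|\rho'-\rho|\leq1$, that $G_0,G_0',G_1$ are tame and mutually close for $4K\leq r\leq\max\set{\rho,\rho'}+1$, and that $|G_0'-G_0|_3\leq Ce^{-\kappa\rho^2/4}$ there. Then
$$
\big|\cB_{\rho'}[G_1,G_0']-\cB_\rho[G_1,G_0]\big|\leq Ce^{-\theta\rho^2/4}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Each $G_\sigma$ is tame and $d\zeta$ is supported in a fixed annulus. So the integrand in \eqref{BulkEqn}, as a density with respect to $g_\cC$, is $\lesssim e^{-(2\kappa-1)r^2/4}$. This gives (1).

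Since $d(\zeta\chi_\rho)=d\zeta+d\chi_\rho$, Item (1) of Lemma \ref{VariationLem} and the divergence theorem yield
$$
\int\zeta\chi_\rho\,(d\mu_{G_1}-d\mu_{G_0})=\cB_\rho[G_1,G_0]-\int_0^1\Lambda_\rho(G_\sigma)[H]\,d\sigma .
$$
Now (2) follows from \eqref{BaseEqn}.

For (3), replacing $\rho$ by $\rho'$ affects only $\set{r\geq\rho-1}$, and the bound on the integrand shows that this costs at most $Ce^{-\theta\rho^2/4}$. Replacing $G_0$ by $G_0'$ changes each of $S$, $dP$, $h$, $Z[H]$, $Q$ and the metric by $\lesssim e^{-\kappa\rho^2/4}$. Away from the support of $d\zeta$, each term of the integrand has two factors of size $\lesssim\eta$, and at least one of these survives in the difference. The total change is therefore at most
$$
C\rho^Ce^{-\kappa\rho^2/4}e^{(1-\kappa)(\rho+2)^2/4}\leq Ce^{-\theta\rho^2/4}. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{RelThm}]
By Item (2) of Lemma \ref{BulkLem}, the expression under the limit equals
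\begin{equation}\label{SplitEqn}
I[G_1]-I[G_0]+\cB_\rho[G_1,G_0]+O(e^{-\theta\rho^2/4}).
\end{equation}
The term $\cB_\rho$ is bounded, and it has a limit as $\rho\to\infty$ because its integrand is dominated by an integrable function.
\end{proof}

\section{Forward monotonicity}\label{MonotoneSec}
We now return to the flow. With $t=e^s$, let
\begin{align*}
I(s)&=\int\chi\big(r/\sqrt t-4K\big)\,d\mu_t,\\
D_\rho(s)&=\int\chi\big(r/\sqrt t-\rho\big)\left(2|S|^2+\frac{|\nabla P|^2}t\right)d\mu_t .
\end{align*}
Both integrals include the region near $\set{r=0}$, where no curvature estimate is available. In cases (A) and (B) put $D(s)=D_{\rho_j}(s)$ for $s\in[j,j+1)$. We prove Theorem \ref{EntropyThm} together with its localized form.

\begin{thm}\label{MonotoneThm}
Let $s_0<s_1$ be sufficiently negative in case \textup{(A)}, or sufficiently positive in case \textup{(B)}. Then
$$
I(s_1)+\int_{s_0}^{s_1}D(s)\,ds\leq I(s_0)+C+C\sum_{s_0-1\leq j\leq s_1}\epsilon_j^\theta ,
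$$
where $C$ is independent of $s_0$ and $s_1$.
\end{thm}

The flux of $\mu_t$ through the cutoff is linear in the soliton defect, and our estimates do not make it small. The next lemma shows that, up to quadratic terms, it is the time derivative of the boundary term \eqref{LambdaEqn}.

\begin{lem}\label{FluxLem}
Suppose that on $\set{4K\leq r\leq\rho+1}$, for all $s\in[s_0,s_1]$, the pair $G(s)$ is tame, satisfies \eqref{SYEqn}, and is close to a fixed tame pair $\bar G$. Then $\cE(s)=I(s)+\cB_\rho[G(s),\bar G]$ satisfies
$$
\left|\cE(s_1)-\cE(s_0)+\int_{s_0}^{s_1}D_\rho(s)\,ds\right|\leq C(1+s_1-s_0)\,e^{-\theta\rho^2/4}.
$$
\end{lem}

\begin{proof}
Let $A(s)=\int\chi(r/\sqrt t-\rho)\,d\mu_t$. The cutoff has compact support and is annihilated by $t\partial_t+V$. Hence \eqref{PointwiseEqn} gives, after rescaling,
$$
A'(s)=-D_\rho(s)-\int d\chi_\rho(Y+\nabla P)\,d\mu_{G(s)} .
$$
On the other hand, by \eqref{RescaledEqn} and Item (2) of Lemma \ref{VariationLem},
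$$
\Lambda_\rho(G(s))[\partial_sG]=\int d\chi_\rho\big(Y+\nabla P+2S(Y)+\Omega(\nabla P,\cdot)\big)\,d\mu_{G(s)} .
$$
The term $\Div(e^Q\Omega)$ has dropped out upon integration by parts, because $\Omega$ is antisymmetric and $\nabla^2\chi_\rho$ is symmetric. By \eqref{SYEqn}, $|S(Y)|+|\Omega(\nabla P,\cdot)|\lesssim\eta^2$. Also by \eqref{SYEqn} and \eqref{RescaledEqn}, $H=\partial_sG$ satisfies the hypothesis of \eqref{BaseEqn}, so the base point $G(s)$ of $\Lambda_\rho$ may be replaced by $\bar G$. As $\Lambda_\rho(\bar G)$ is linear and independent of $s$, adding the two identities gives
$$
\frac d{ds}\Big(A(s)+\Lambda_\rho(\bar G)[G(s)-\bar G]\Big)=-D_\rho(s)+O(e^{-\theta\rho^2/4}).
$$
By Item (2) of Lemma \ref{BulkLem}, the quantity being differentiated equals
$$
\cE(s)+\int\zeta\chi_\rho\,d\mu_{\bar G}+O(e^{-\theta\rho^2/4}).
$$
The middle term is constant, so integration in $s$ proves the claim.
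\end{proof}

\begin{proof}[Proof of Theorem \ref{EntropyThm}]
Lemma \ref{PotentialLem} provides $F$. The difference of two such functions solves the heat equation and is bounded by $Ct$. It vanishes by the maximum principle for bounded solutions, applied from times tending to $0$.

Let $\bar G$ be the rescaled pair of the second flow at time $\bar t$. By Item (2) of Proposition \ref{DecayProp} and Theorem \ref{RelThm}, $E_{rel}(e^s)=E_{rel}[G(s),\bar G]$ exists and is at least $-I[\bar G]-C$. Let $\rho\to\infty$ in Lemma \ref{FluxLem}. The formula follows from \eqref{SplitEqn} and monotone convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MonotoneThm}]
For $s\in[j,j+1]$ let $\cE_j(s)=I(s)+\cB_{\rho_j}[G(s),\bar G_j]$. By Proposition \ref{DecayProp} and Lemma \ref{FluxLem}, for $j\leq s\leq s'\leq j+1$,
$$
\cE_j(s')+\int_s^{s'}D\leq\cE_j(s)+C\epsilon_j^\theta .
$$
By Proposition \ref{DecayProp} and Item (3) of Lemma \ref{BulkLem},
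$$
|\cE_{j+1}(j+1)-\cE_j(j+1)|\leq C\epsilon_j^\theta .
$$
Sum these inequalities from $s_0$ to $s_1$. At the two endpoints use $|\cE_j-I|\leq C$, which is Item (1) of Lemma \ref{BulkLem}.
\end{proof}

\section{Limits of rescalings}\label{LimitSec}
In this section we prove the remaining results of the introduction. We are in case (A) with $t_i\to0$, or in case (B) with $t_i\to\infty$.

\begin{prop}\label{LimitProp}
Let $J\subseteq(0,\infty)$ be an open interval, and suppose that
\begin{equation}\label{SmallEqn}
\int_{\log(at_i)}^{\log(a't_i)}D(s)\,ds\to0\quad\mbox{for every }[a,a']\subset J .
\end{equation}
Then any limit of the $g_i$ over $J$ satisfies \eqref{ExpanderEqn}, with potential a subsequential limit of $F_i(t)=t_i^{-1}F(t_it)$.
\end{prop}

\begin{proof}
The functions $t_i^{-1/2}r$ are bounded on compact subsets of the limit, and by Lemma \ref{PotentialLem} so are the $F_i$. They solve \eqref{HeatEqn} for smoothly converging metrics, so a subsequence converges locally smoothly. The associated $Q_i$ then converge, so the densities $t^{-n/2}e^{Q_i/t}$ have positive lower bounds on compact subsets. As $\rho_j\to\infty$, the cutoff in $D$ equals $1$ on any such subset for large $i$. By scale invariance, \eqref{SmallEqn} now says that $S_i\to0$ in $L^2_{loc}$.
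\end{proof}

We use the following result of Bamler. The entropy bound is \cite[Theorem 8.1]{Bamler1}, the convergence is from \cite{Bamler2}, and the structure of the limit is from \cite[Section 2]{Bamler3}. See the appendix of \cite{Bamler4} for noncompact manifolds.

\begin{thm}[Bamler]\label{BamlerThm}
Let $(M_i,g_i(t))$, $t\in(0,1]$, be $n$-dimensional Ricci flows and let $x_i\in M_i$ satisfy $\inf_i\vol_{g_i(1)}B(x_i,1/2)>0$. Let $\nu^i_t$ be the conjugate heat kernel measures based at $(x_i,1)$. Then the pointed Nash entropies at $(x_i,1)$ and time scale $1/4$ are bounded below, and a subsequence $\mathbb F$-converges to a metric flow. Over $(0,1)$ this flow is the union of a Ricci flow spacetime $\mathcal R$ and a singular set of parabolic codimension at least four. On $\mathcal R$ the convergence is smooth, and the densities of the $\nu_t^i$ converge smoothly to a positive function.
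\end{thm}

\begin{proof}[Proof of Theorems \ref{BlowupThm} and \ref{BlowdownThm}]
Take $\theta$ from the Dini condition, so that $\sum\epsilon_j^\theta<\infty$. In case (B), fix $s_0$ and let $s_1\to\infty$ in Theorem \ref{MonotoneThm}. As $I\geq0$, $D$ is integrable near $+\infty$.

In case (A), Item (3) of Lemma \ref{PotentialLem} gives
$$
I(\log t)\leq Ct^{-n/2}\vol_{g(t)}\big(\{r\leq(4K+1)\sqrt t\}\big).
$$
The annulus $\{\sqrt t\leq r\leq(4K+1)\sqrt t\}$ lies in the exterior region at time $t/K_0^2$, so its volume at that time is at most $Ct^{n/2}$. Since $R\geq-n/(2t)$, this volume grows by a factor of at most $K_0^n$ up to time $t$. Hypothesis (2) therefore gives $\liminf_{s\to-\infty}I(s)<\infty$. Letting $s_0\to-\infty$ along a suitable sequence in Theorem \ref{MonotoneThm} shows that $D$ is integrable near $-\infty$.

In both cases \eqref{SmallEqn} holds with $J=(0,\infty)$ for every sequence $t_i$. So every limit is an expander by Proposition \ref{LimitProp}.

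Now choose $x_i$ with $r(x_i)=2K_0\sqrt{t_i}$. By \eqref{ExteriorEqn}, Theorem \ref{BamlerThm} applies. It remains to check that $t_i^{-1/2}r$ stays bounded on compact subsets of $\mathcal R$. Let $a_i=r_1/4$ in case (A) and $a_i=t_i$ in case (B), so that $a_i^2/t_i\to\infty$. Let $\Psi$ be smooth and nondecreasing, with $\Psi(x)=x$ for $x\leq1$ and $\Psi$ constant for $x\geq2$. Set
$$
u_i(\cdot,t)=t_i^{-1}a_i^2\,\Psi\big(a_i^{-2}b(\cdot,t_it)\big).
$$
This function is constant outside a compact set and is extended by that constant to $M$. By \eqref{BarrierEqn}, with respect to $g_i$,
$$
u_i(x_i,1)+|\nabla\sqrt{u_i}|+|(\partial_t-\Delta)u_i|\leq C .
$$
Since $\frac d{dt}\int u_i\,d\nu^i_t=\int(\partial_t-\Delta)u_i\,d\nu^i_t$, it follows that $\int u_i\,d\nu_t^i\leq C$ for $t\in(0,1)$. The densities of the $\nu^i_t$ have positive lower bounds on compact subsets of $\mathcal R$, and the $\sqrt{u_i}$ are uniformly Lipschitz in space. So the $u_i$ are bounded on compact subsets of $\mathcal R$. As $a_i^2/t_i\to\infty$, the same is true of $b/t_i$ and hence of $r^2/t_i$.
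\end{proof}

\begin{proof}[Proof of Corollary \ref{SmoothCor}]
Use the base points $x_i$ above. By the curvature bound, \eqref{ExteriorEqn} and Hamilton's compactness theorem \cite{Hamilton}, a subsequence converges to a complete flow on a manifold $M_\infty$, with $|\Rm|\leq C/t$ and $R\geq0$. The gradient bound in \eqref{BarrierEqn} shows that this is a limit in our sense. Hence it is an expander, and at time $1$ its potential satisfies $\Delta f=R+\frac n2\geq\frac n2$.

We claim that $\Sigma_i=\{r\leq2K_0\sqrt{t_i}\}$ stays within bounded $g_i(1)$-distance of $x_i$. Suppose this fails along a subsequence. The set $\Sigma_i$ is connected, being a retract of $U$ or $M$. Its boundary has a fixed number $k$ of components, each of diameter at most $C$. Given $L$, the values of $d(x_i,\cdot)$ on the $L$-neighborhood of $\partial\Sigma_i$ form a set of measure at most $k(2L+C)$. So, for large $i$, $\Sigma_i$ contains a ball of radius $L$ whose center is within $k(2L+C)+1$ of $x_i$. By Lemma \ref{PotentialLem}, $M_\infty$ then contains a ball $B(y,L)$ on which $|f|\leq C_1$, with $C_1$ independent of $L$. The function $f-3C_1L^{-2}d(y,\cdot)^2$ has an interior maximum on this ball. At that point Laplacian comparison, in the barrier sense, gives $\frac n2\leq CL^{-2}(1+L)$. This is false for large $L$, which proves the claim.

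Thus, for each large $\rho$, the whole of $\{r\leq\rho\sqrt{t_i}\}$ takes part in the convergence. By \eqref{ConeEqn} and \eqref{ExteriorEqn}, the rescaled conical coordinates subconverge. In the limit $M_\infty$ is the union of a compact domain diffeomorphic to $\Sigma_i$ and of $[2K_0,\infty)\times N$, and on the latter $|\nabla_\cC^k(g_\infty(1)-g_\cC)|\leq C_kr^{-2-k}$. This gives the asymptotics and the diffeomorphism type. Finally, Munteanu--Wang \cite{MW} proved that a complete noncompact expander with $R\geq-\frac{n-1}2$ either has one end or is the product of a line and a compact Einstein manifold. Such a product is not asymptotically conical, so $N$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BreatherCor}]
After translating time and rescaling, we may assume $[t_0,t_1]=[1,\lambda]$. Extend the flow to $[1,\infty)$ by $g(\lambda t)=\lambda\phi^*g(t)$. Then $\tilde g(t)=g(1+t)$ is in case (B). As $\epsilon_j\to0$, Theorem \ref{MonotoneThm} gives $\int_{s_0}^sD=o(s)$ as $s\to\infty$. Hence there are integers $k_i\to\infty$ so that \eqref{SmallEqn} holds with $t_i=\lambda^{k_i}$ and $J=(1,\lambda^2)$. Moreover,
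$$
(\phi^{-k_i})^*\tilde g_i(t)=g(t+\lambda^{-k_i})\to g(t)\quad\mbox{smoothly on }M\times J .
$$
If $g(\lambda)$ is flat, then it has Euclidean volume growth and so is $\Real^n$, which is an expander. Otherwise pick $y$ with $\Rm(y,\lambda)\neq0$. The curvature of $\tilde g$ at $(\phi^{-k_i}(y),\lambda t_i)$ is at least $c/t_i$, so \eqref{ExteriorEqn} gives $r(\phi^{-k_i}(y))\leq C\sqrt{t_i}$. By \eqref{BarrierEqn}, the functions $t_i^{-1/2}r\circ\phi^{-k_i}$ are then locally bounded on $M$. Thus $g|_J$ is a limit of the $\tilde g_i$, and it is an expander by Proposition \ref{LimitProp}. The scaling relation extends this to all times.
\end{proof}

\appendix

\section{Auxiliary lemmas}\label{AuxApp}
Let $g_*=dr^2+m^2\gamma$ be the metric on $\Real\times N$ from the proof of Proposition \ref{DecayProp}; here it is used to define $|\cdot|_k$. Fix $\delta\in(0,1)$ and $\kappa'=(1+\delta)^{-4}$. Let $d\geq2$, $\epsilon\in[0,1]$ and $W=\set{|r-r_*|<d+1}$. A tensor on $W\times[0,1]$ is \emph{controlled} if it is smooth and $|\cdot|_k\leq C_k$ for all $k$. We consider controlled solutions $g(\tau)$ of the Ricci flow equation on $W\times[0,1]$ with $(1+\delta)^{-1}g_*\leq g\leq(1+\delta)g_*$. The constants below depend on $\delta$, $g_*$ and the constants in the hypotheses, but not on $r_*$, $d$, $\epsilon$ or $L$.

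\begin{lem}\label{LocalityLem}
Let $X,X'$ be controlled tensors with $|X|+|X'|\leq C\epsilon$ at $\tau=0$. Suppose that, for some smooth tensor $\Theta$,
\begin{gather*}
|\partial_\tau X-\Delta X-\Div\Theta|+|\Theta|\leq C(|X|+|X'|),\\
|\partial_\tau X'|\leq C(|X|+|\nabla X|+|X'|).
\end{gather*}
Then at $r=r_*$, for all $\tau\in[0,1]$ and all $k$,
$$
|X|_k+|X'|_k\leq C_k(1+\vol W)\big(\epsilon+e^{-d^2/4}\big)^{\kappa'} .
$$
\end{lem}

\begin{proof}
Let $\psi=\chi(|r-r_*|-d)$ and
$$
\xi=-\frac{(r-r_*)^2}{4(1+\delta)^2(1+\delta-\tau)} .
$$
As $|\nabla r|^2\leq1+\delta$, one has $\partial_\tau\xi\leq-(1+\delta)|\nabla\xi|^2$. Put $v=\psi e^\xi$ and $\mathcal J=\int(|X|^2+|X'|^2)v^2$. Integration by parts gives
\begin{multline*}
\mathcal J'\leq C\mathcal J+\int\Big(2|X|^2v^2\partial_\tau\xi-2|\nabla X|^2v^2+4|X||\nabla X|\,v|\nabla v|\Big)\\
+C\int(|X|+|X'|)\big(|\nabla X|v^2+|X|\,v|\nabla v|\big).
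\end{multline*}
Bound the cross term in the first line by
$$
2(1+\delta/4)^{-1}|\nabla X|^2v^2+2(1+\delta/4)|X|^2|\nabla v|^2 ,
$$
and apply Young's inequality with a small parameter to the second line. This yields
$$
\mathcal J'\leq C\mathcal J+2\int|X|^2\big(v^2\partial_\tau\xi+(1+\delta/2)|\nabla v|^2\big).
$$
Since $(1+\delta/2)|\nabla v|^2\leq(1+\delta)v^2|\nabla\xi|^2+C|\nabla\psi|^2e^{2\xi}$, we obtain
$$
\mathcal J'\leq C\mathcal J+C\vol(W)\exp\left(-\frac{d^2}{2(1+\delta)^3}\right).
$$
Also $\mathcal J(0)\leq C\vol(W)\epsilon^2$, and $v\geq c>0$ on $\set{|r-r_*|\leq1}$. By Gronwall's inequality, the $L^2$ norm of $(X,X')$ on this set is at most $C(\vol W)^{1/2}(\epsilon+e^{-d^2/4})^{(1+\delta)^{-3}}$. For a controlled tensor, interpolation on a ball of fixed size bounds $|\cdot|_k$ by a constant times the $L^2$ norm to the power $(1+\delta)^{-1}$. The lemma follows.
\end{proof}

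\begin{lem}\label{CompareLem}
Let $g,\bar g$ be two solutions as above and let $F,\bar F$ solve \eqref{HeatEqn} along them, with $F/L$ and $\bar F/L$ controlled for some $L\geq1$. If $|g-\bar g|_2\leq C\epsilon$ and $F=\bar F$ at $\tau=0$, then at $r=r_*$
$$
|g-\bar g|_k+L^{-1}|F-\bar F|_k\leq C_k(1+\vol W)\big(\epsilon+e^{-d^2/4}\big)^{\kappa'} .
$$
\end{lem}

\begin{proof}
Following \cite{Kotschwar}, let $h=g-\bar g$, let $A=\nabla-\bar\nabla$, and let $T=\Rm-\overline{\Rm}$ be the difference of the $(3,1)$ curvature tensors. The evolution equations of the metric and the connection give
$$
|\partial_\tau h|\leq C|T|,\qquad|\partial_\tau A|\leq C(|\nabla T|+|h|+|A|).
$$
The evolution equation of the curvature gives
$$
\partial_\tau T-\Delta T=(\Delta-\bar\Delta)\overline{\Rm}+O(|h|+|T|).
$$
With $\Theta^a=g^{ab}\nabla_b\overline{\Rm}-\bar g^{ab}\bar\nabla_b\overline{\Rm}$, one has $|\Theta|\leq C(|h|+|A|)$ and $(\Delta-\bar\Delta)\overline{\Rm}=\Div\Theta+O(|A|)$. Finally, $\varphi=(F-\bar F)/L$ satisfies
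$$
|(\partial_\tau-\Delta)\varphi|=L^{-1}|(\Delta-\bar\Delta)\bar F|\leq C(|h|+|A|).
$$
Apply Lemma \ref{LocalityLem} with $X=(T,\varphi)$ and $X'=(h,A)$.
\end{proof}

\section{Geometric computations}\label{ComputeApp}

\begin{proof}[Proof of Lemma \ref{IdentityLem}]
Along the Ricci flow,
$$
(\partial_t-\Delta_L)\nabla^2F=\nabla^2(\partial_t-\Delta)F=0,\quad(\partial_t-\Delta_L)\Ric=0,\quad(\partial_t-\Delta_L)g=-2\Ric .
$$
These give $(\partial_t-\Delta_L)S=0$. The operator $\partial_t-\Delta$ takes $|\nabla F|^2$ to $-2|\nabla^2F|^2$, takes $\Delta F$ to $2\langle\Ric,\nabla^2F\rangle$, and takes $R$ to $2|\Ric|^2$. Hence
\begin{align*}
(\partial_t-\Delta)Q&=-2|\nabla^2F|^2+4t\langle\Ric,\nabla^2F\rangle-2t^2|\Ric|^2+2\Delta F-2tR-n\\
&=-2|S|^2-\frac n2 .
\end{align*}
By the contracted Bianchi identity,
$$
\Div S=\nabla\Delta F+\Ric(\nabla F)-\frac t2\nabla R .
$$
Therefore
$$
2t\Div S+2S(\nabla F)=2t\nabla\Delta F-t^2\nabla R+\nabla|\nabla F|^2-\nabla F=\nabla P
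$$
and
$$
2\Div S-\nabla\tr S=\nabla\Delta F+2\Ric(\nabla F)=\partial_t(\nabla F).
$$
Next, by the equation for $Q$ and its definition,
\begin{align*}
t^2w^{-1}(\partial_t-R)w&=-nt-Q+t\Delta Q-2t|S|^2-t^2R\\
&=-|\nabla F|^2-t\Delta(F-P)-2t|S|^2 .
\end{align*}
Since $t\nabla w=w\nabla(F+P)$,
$$
t\,w^{-1}\Div\big(w\nabla(F-P)\big)=t\Delta(F-P)+|\nabla F|^2-|\nabla P|^2 .
$$
Adding the last two identities gives \eqref{PointwiseEqn}, and hence also \eqref{ClosedEqn}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{VariationLem}]
Denote the variation by a prime. One has $(dv)'=\frac12\tr h\,dv$ and
\begin{align*}
(|\nabla f|^2)'&=2\langle\nabla f,\nabla\varphi\rangle-h(\nabla f,\nabla f),\\
(\Delta f)'&=\Delta\varphi-\langle h,\nabla^2f\rangle-\langle\Div h-\tfrac12\nabla\tr h,\nabla f\rangle,\\
R'&=-\Delta\tr h+\Div\Div h-\langle h,\Ric\rangle .
\end{align*}
For $Z=Z_G[H]$,
\begin{multline*}
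\Div Z+\langle Z,\nabla f\rangle=\Delta(2\varphi+\tr h)+\langle\nabla(2\varphi+\tr h),\nabla f\rangle-\Div\Div h\\
-2\langle\Div h,\nabla f\rangle-\langle h,\nabla^2f\rangle-h(\nabla f,\nabla f).
\end{multline*}
Comparing these gives
$$
Q'+\tfrac12\tr h=\Div Z+\langle Z,\nabla f\rangle-\langle S,h\rangle .
$$
Multiplying by $e^Q$ and using $\nabla f=\nabla Q-\nabla P$ proves (1).

For (2), the first identity in \eqref{BianchiEqn} gives
$$
Z_G[(2S,P-\tr S)]=2\nabla P-2\Div S-2S(\nabla f)=\nabla P .
$$
Moreover,
$$
\Div(\Lie_Yg)=\Delta Y+\nabla\Div Y+\Ric(Y),\qquad\Div\Omega=\Delta Y-\nabla\Div Y-\Ric(Y),
$$
where $(\Div\Omega)_j=\nabla^i\Omega_{ij}$. Hence
\begin{align*}
Z_G[(\Lie_Yg,Yf)]&=2\nabla^2f(Y)-\Omega(\nabla f,\cdot)+\nabla\Div Y-\Delta Y-\Ric(Y)\\
&=Y+2S(Y)-\Omega(\nabla f,\cdot)-\Div\Omega .
\end{align*}
Substituting $\nabla f=\nabla Q-\nabla P$ and adding the two expressions proves (2).
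\end{proof}

\end{document}
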